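\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\ppt}{ppt}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
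\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Lifts of log canonical complete intersections]{Lifts of log canonical complete intersections are perfectoid pure in large characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, once $p$ exceeds a bound depending only on the dimension, every lift to mixed characteristic of a log canonical complete intersection singularity of characteristic $p$ is perfectoid pure. If the singularity is canonical and isolated, every lift is perfectoid BCM-regular. The analogous statements for $F$-purity, quasi-$F$-splitting and strong $F$-regularity are false.
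\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Perfectoid purity \cite{p-pure} and perfectoid BCM-regularity \cite{MS} take the place of $F$-purity and strong $F$-regularity in mixed characteristic. They imply the expected conditions on discrepancies: for example, a normal Gorenstein perfectoid pure ring is log canonical \cite[Theorem~C]{p-pure}. This paper concerns the opposite direction.

Let $X$ be a variety over an algebraically closed field $k$ of characteristic $p$. By a \emph{lift} of $X$ at a closed point $x$ we mean a $p$-torsion free complete Noetherian local ring $R$ with $R/pR\simeq\widehat{\cO}_{X,x}$. The ring $R$ is \emph{perfectoid pure} if it admits a pure map to a perfectoid ring. Its threshold $\ppt(R;\dv(p))$ is the supremum of those $\beta\in\Z[1/p]_{\ge0}$ for which the map $R\to B$, $1\mapsto p^\beta$, is pure for some perfectoid $R$-algebra $B$ containing compatible $p$-power roots of $p$.

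A complete intersection $R$ is perfectoid pure if $R/pR$ is $F$-pure \cite[Theorem~6.6]{p-pure}. Yoshikawa \cite[Theorem~A]{Yos1} showed that quasi-$F$-splitting of $R/pR$ suffices. However large $p$ is, neither condition follows from a bound on discrepancies. The cone over the Fermat quartic surface is log canonical, but it is not quasi-$F$-split when $p\equiv3 \bmod 4$ (cf.~\cite{Yobuko}). In every characteristic there are canonical threefolds that are not $F$-pure \cite{CTW} and canonical fourfolds that are not quasi-$F$-split \cite{TY}. Beyond the quasi-$F$-split range, Yoshikawa used the criterion of \cite{Yos2} to treat homogeneous lifts of cones over quasi-smooth Calabi--Yau and Fano hypersurfaces, with explicit bounds on $p$ \cite{Yos3}.

Our first main result replaces quasi-$F$-splitting by log canonicity.

\begin{theoremA}\label{A}
For every $d\ge1$ there is an integer $p_0(d)$ with the following property. Let $X$ be a $d$-dimensional local complete intersection over an algebraically closed field of characteristic $p>p_0(d)$. If $X$ is log canonical, or more generally semi-log canonical, then every lift $R$ of $X$ at a closed point is perfectoid pure, and
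\[
\ppt(R;\dv(p))>1-\frac{2d+1}{p}.
\]
\end{theoremA}

The bound on $p$ does not depend on the singularity or on the lift. We assume nothing about the singular locus or the degrees of the equations, and $X$ need not have a resolution. The order $1/p$ of the error is optimal, since the Fermat cubic cone has threshold $1-p/(p^2-1)$ for $p\equiv2\bmod3$ \cite{Yos1}. Some condition on $p$ is necessary, because of the K3 examples with $p=2$ in \cite{Yos3}. Corollary~\ref{ramified} extends the purity statement to bases of bounded ramification.

The next result is a form of the theorem of Hara \cite{Hara} and Mehta--Srinivas \cite{MeS} in which the bound on $p$ depends only on the dimension. By \cite{CTW}, there is no such statement for strong $F$-regularity.

\begin{theoremA}\label{B}
After enlarging $p_0(d)$, the ring $R$ in Theorem~\ref{A} is perfectoid BCM-regular in each of the following cases.
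\begin{enumerate}
\item $R[1/p]$ is regular.
\item $X$ is canonical and $\Spec R[1/p]$ has finitely many non-regular points.
\end{enumerate}
In particular, every lift of an isolated canonical complete intersection singularity of dimension $d$ and characteristic $p>p_0(d)$ is perfectoid BCM-regular.
\end{theoremA}

Both theorems come from a result on pairs. We call $(A,f^sp^\beta)$ perfectoid pure if the map $A\to B$, $1\mapsto f^sp^\beta$, is pure for some perfectoid $A$-algebra $B$ with compatible $p$-power roots of $f$ and $p$.

\begin{theoremA}\label{C}
Fix $n\ge1$, a rational number $c>0$, and $\varepsilon>0$. There is an integer $p_0(n,c,\varepsilon)$ such that the following hold for every algebraically closed field $k$ of characteristic $p>p_0(n,c,\varepsilon)$, every $f\in A:=W(k)[[x_1,\dots,x_n]]$, and all $s,\beta\in\Z[1/p]_{\ge0}$ with $s<c$.
\begin{enumerate}
\item If $(A/pA,f^c)$ is log canonical and $\beta\le1-(n+1)/p$, then $(A,f^sp^\beta)$ is perfectoid pure.
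\item If $(A,f^cp^b)$ is log canonical and $\beta\le b-\varepsilon$, then $(A,f^sp^\beta)$ is perfectoid pure.
\end{enumerate}
\end{theoremA}

We now describe the proof. It is a compactness argument and gives no explicit value of $p_0$. We measure the failure of purity by a number $w_c(f)\in[0,1]$, the \emph{defect}. A sequence of counterexamples $f_i$ with $p_i\to\infty$ has a log canonical limit in equal characteristic zero. After rescaling the variables, a resolution of this limit produces functions $g_i$, close to $f_i$, that have tame log resolutions with bounded multiplicities. We bound $w_c(g_i)$ using the Hodge--Tate spectral sequence and logarithmic Akizuki--Nakano vanishing (Theorem~\ref{bound}).

The main difficulty is to return from $g_i$ to $f_i$, whose singularities are of unbounded complexity. For this we prove that a perturbation modulo $p^{M+2}$ cannot increase the defect, where $M$ does not depend on $p$ (Theorem~\ref{rigid} and Proposition~\ref{tube}). The proof combines a tubular neighborhood theorem for $\cO^+/p$ with a maximum principle that follows from Andr\'e's flatness lemma.

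Several ideas are borrowed. Limits of singularities were used for log canonical thresholds in \cite{dFM,Kollar,dFEM10}, and Theorem~\ref{rigid} plays the role of the $\m$-adic semicontinuity theorem of \cite{Kollar,dFEM10}. The use of Akizuki--Nakano vanishing is modeled on \cite{Hara,MeS}. The computation on toric charts is Faltings' method, as in \cite{BMS}. Tubular neighborhood theorems with coefficients prime to $p$ are due to Huber \cite{Huber}. The Cohen--Macaulay property of perfectoid covers of complete intersections, and the passage from a positive threshold to Theorem~\ref{B}(1), appear in \cite{p-pure}; see also \cite{Yos1}.

\section{Preliminary}

\subsection{Notation}
\begin{enumerate}
\item We let $k$ be an algebraically closed field of characteristic $p$ and set $W:=W(k)$. We write $C$ for the completed algebraic closure of $W[1/p]$ and $O$ for its ring of integers. We fix a multiplicative system of powers $p^a\in C$ for $a\in\Q$, and a generator $\zeta$ of $\Z_p(1)$. Thus $\zeta^\alpha$ is a root of unity for $\alpha\in\Z[1/p]$.
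\item The letter $q$ denotes a power of $p$. For $q>1$, a primitive $q$-th root of unity $\zeta_q$ satisfies $|\zeta_q-1|=|p|^{p/(q(p-1))}$.
\item The word \emph{almost} refers to the maximal ideal of $O$, and $\approx$ denotes an almost isomorphism. An element is almost zero if this ideal kills it.
\item We write $x=(x_1,\dots,x_n)$ and $z=(z_1,\dots,z_n)$, and set $A:=W[[x]]$ and $\m:=(p,x)$. For $f\in A$, its image in $k[[x]]$ is $\bar f$.
\item For a complex of modules, $R\Gamma_z$ is the tensor product with the \v Cech complex of $z$. We set $H^i_z(S,\cF):=H^iR\Gamma_zR\Gamma(S,\cF)$, and similarly for other finitely generated ideals.
\end{enumerate}

\subsection{Log canonical pairs}
Let $S$ be an excellent regular ring. A prime divisor $E$ on a normal birational model $Y$ of $\Spec S$ has a valuation $v_E$ and a log discrepancy $\ld(E):=1+\mathrm{ord}_EK_{Y/S}$. A pair $(S,\prod\fa_j^{c_j})$ is \emph{log canonical} (lc) if $\ld(E)\ge\sum c_jv_E(\fa_j)$ for all $E$. Here $v_E(0)=\infty$, and a nonzero principal ideal may have a negative exponent. We use the following standard facts in characteristic zero; see \cite{dFM,dFEM11} for the formal setting. Let $\K$ be an algebraically closed field of characteristic zero.
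\begin{itemize}
\item[(L1)] If $S\supseteq\Q$, projective log resolutions exist \cite{Temkin} and detect log canonicity. Log canonicity is preserved by regular base change and by crepant pullback along finite covers. If $S$ is local, it can be tested on divisors centered at the closed point.
\item[(L2)] If a pair on $\K[[x_0,x]]$ with nonnegative exponents has lc restriction to $x_0=0$, then its product with $x_0$ is lc. (Add a high power of the maximal ideal to each ideal and apply \cite[Theorem~5.50]{KM}.)
\item[(L3)] In an lc pair on $\K[[x]]$, a factor $\fa^t$ with $0\le t\le l$ may be replaced by $(h_1\cdots h_l)^{t/l}$, where the $h_j$ are general $\K$-linear combinations of generators of $\fa$.
\end{itemize}
In characteristic $p$ we use the following three results.

\begin{theorem}[inversion of adjunction, \cite{IR}]\label{IR}
Let $X\subseteq\mathbb{A}^n_k$ be a reduced local complete intersection of codimension $r<n$ through the origin, with ideal $I$. If $X$ is semi-log canonical, then $\ld(E)\ge rv_E(I)$ for every $E$ over $\mathbb{A}^n_k$ centered at the origin. If $X$ is canonical, the inequality is strict.
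\end{theorem}

The statement in \cite{IR} concerns Mather--Jacobian discrepancies, which are the usual discrepancies for local complete intersections.

\begin{theorem}[{\cite[Theorem~3.3]{HW}}]\label{HW}
If $h\in k[[x]]$ does not lie in $(x_1^q,\dots,x_n^q)$, then $v_E(h)\le(q-1)\ld(E)$ for every $E$.
\end{theorem}

\begin{theorem}[{\cite[Corollary~3.8]{Hara}}]\label{KAN}
Let $Y$ be smooth over $k$ and projective over an affine variety, with $\dim Y<p$. Let $E$ be a simple normal crossing divisor such that $(Y,E)$ lifts to $W/p^2$. If $H$ is an ample $\Q$-divisor whose fractional part is supported on $E$, then
\[
H^i\bigl(Y,\Omega^j_Y(\log E)(-E-\lfloor-H\rfloor)\bigr)=0\qquad\text{for } i+j>\dim Y.
\]
\end{theorem}

\subsection{Perfectoid rings}
For an element $h$ of a perfectoid ring $B$, \emph{adjoining roots of $h$} means passing to $(B\langle Y^{1/p^\infty}\rangle/(Y-h))_{\mathrm{perfd}}$. This is the universal perfectoid $B$-algebra with a compatible system of $p$-power roots of $h$.

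\begin{theorem}[Andr\'e's flatness lemma, {\cite[Theorem~7.14 and its proof]{BS}}]\label{andre}
Adjoining roots of an element is $p$-completely faithfully flat. Moreover, every perfectoid ring has a $p$-completely faithfully flat perfectoid extension that is absolutely integrally closed.
\end{theorem}

If $h_1,\dots,h_r$ already have compatible roots in $B$, then the $p$-adic completion of $B/(h_1^{1/p^\infty},\dots,h_r^{1/p^\infty})$ is perfectoid \cite[Section~7]{BS}.

Cohomology of adic spaces over $C$ is always taken in the $v$-topology. On an affinoid perfectoid space, $\cO^+$ is almost acyclic \cite[Proposition~8.8]{diamonds}. For a smooth rigid space $U$ there is a natural multiplicative \emph{Hodge--Tate map} $H^j(U,\cO)\to\Gamma(U,\Omega^j_U)$, which sends the Kummer class of a unit $y$ to $d\log y$ \cite[Proposition~3.23, Lemma~3.24]{survey}.

A normal Gorenstein complete local ring $R$ is \emph{perfectoid BCM-regular} if $R\to B$ is pure for all perfectoid big Cohen--Macaulay $R^+$-algebras $B$ \cite[Definition~6.9]{MS}. The next theorem is needed only for Theorem~\ref{B}.

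\begin{theorem}\label{disc}
Let $R$ be a complete local domain of mixed characteristic with residue field $k$. Call $g\in R$ a \emph{discriminant} if there is a finite extension $A_0=W[[t_1,\dots,t_d]]\subseteq R$ with $0\ne g\in A_0$ and $A_0[1/g]\to R[1/g]$ \'etale.
\begin{enumerate}
\item \textup{(\cite[Theorem~0.1]{Heitmann})} At each regular point of $\Spec R[1/p]$ some discriminant does not vanish.
\item \textup{(\cite[Lemma~5.1.6]{CLMST})} Suppose that $\eta\in H^{d+1}_{\m_R}(R)$ vanishes over some perfectoid big Cohen--Macaulay $R^+$-algebra. Then $(g)_{\mathrm{perfd}}$ kills the image of $\eta$ in $H^{d+1}_{\m_R}((R\otimes_{A_0}A_{0,\infty})_{\mathrm{perfd}})$. Here $A_{0,\infty}$ is the completed extension of $A_0$ by the $p$-power roots of $p,t_1,\dots,t_d$.
\end{enumerate}
\end{theorem}

\section{The defect}
In this section, we define the defect, relate it to perfectoid purity, and study its behavior when the variables are rescaled.

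\begin{notation}\label{not:B}
Fix a rational number $c>0$. Let $P$ be one of $A$, $O\langle z\rangle$, $O\langle z,t\rangle$, where $t$ is a single variable. Let $P_\infty$ be the perfectoid ring obtained by extending scalars to $O$, adding all $p$-power roots of the variables, and completing $p$-adically.

Let $f\in P$ be given with a factorization $f=\prod_jf_j^{e_j}$; if none is specified, we use the trivial one. Let $B_f$ be obtained from $P_\infty$ by adjoining roots of each $f_j$, and set $f^s:=\prod_jf_j^{se_j}\in B_f$ for $s\in\Z[1/p]_{\ge0}$. By Theorem~\ref{andre}, $B_f$ is $p$-torsion free and $B_f/p^a$ is faithfully flat over $P_\infty/p^a$ for all $a>0$.
\end{notation}

\begin{definition}
The \emph{defect} of $f\in A$ is
\[
w_c(f):=\sup\{a\in[0,1]\cap\Q\mid f^s\in(x,p^a)B_f\text{ for some }s<c\}.
\]
For $f\in O\langle z\rangle$ we use the same definition with $z$ in place of $x$.
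\end{definition}

We use two consequences of flatness repeatedly. First, $p^\delta h\in(x,p^a)B_f$ if and only if $h\in(x,p^{a-\delta})B_f$, for $0\le\delta\le a$. Second, consider two ideals of $B_f$ that contain $p$ and are generated by monomials in the roots of $p$ and of the variables. Their intersection is generated by least common multiples of the generators, because this is true in $P_\infty/p$.

\begin{proposition}\label{fedder}
Let $f\in A$, and let $s,\beta\in\Z[1/p]_{\ge0}$ satisfy $s<c$ and $\beta<1-w_c(f)$.
\begin{enumerate}
\item The map $A\to B_f$, $1\mapsto p^\beta f^s$, is pure.
\item Suppose that $f=f_1^e\cdots f_r^eh$ with $f_j\in\m$, and that $c=1/e$. Set $R:=A/(f_1,\dots,f_r)$ and let $R_\infty$ be the $p$-adic completion of $B_f/(f_1^{1/p^\infty},\dots,f_r^{1/p^\infty})$. Then $R\to R_\infty$, $1\mapsto p^\beta h^s$, is pure.
\end{enumerate}
\end{proposition}

\begin{proof}
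Let $\E_R\subseteq\E_A$ be the injective hulls of $k$ over $R$ and $A$, and let $\eta$ generate their common socle. Purity of each map means that $\eta$ has nonzero image after tensoring the map with the injective hull. By flatness, $\eta\otimes b=0$ in $\E_A\otimes B_f$ if and only if $b\in\m B_f$. Now $p^\beta f^s\in\m B_f$ would give $f^s\in(x,p^{1-\beta})B_f$, which is impossible. This proves (1).

For (2), suppose that $\eta\otimes p^\beta h^s=0$ in $\E_R\otimes R_\infty$. Then it vanishes in $\E_R\otimes B_f/(f_1^\delta,\dots,f_r^\delta)$ for some $0<\delta<1$. Since each $f_j$ kills $\E_R$, multiplication by $(f_1\cdots f_r)^{1-\delta}$ maps this module to $\E_A\otimes B_f$. Hence $p^\beta h^s(f_1\cdots f_r)^{1-\delta}\in\m B_f$. This element divides $p^\beta f^{s'}$ for $s'<c$ close to $c$, contradicting (1).
\end{proof}

For $f\in A$ and rational $\theta>0$, we set $f_\theta:=f(p^\theta z)\in O\langle z\rangle$, with the induced factorization.

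\begin{proposition}\label{zoom}
Let $f\in A$.
\begin{enumerate}
\item We have $w_c(f)\le w_c(f_\theta)$.
\item Suppose that a divisor $E$ over $k[[x]]$, centered at the closed point, satisfies $\ld(E)\le cv_E(\bar f)$ and $v_E(\bar f)\le\lambda v_E((x))$. If $\lambda\theta\le1$, then
\[
w_c(f_\theta)\ge\min\{1,\ n\theta+(1-\lambda\theta)w_c(f)\}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
The substitution $x_j^{1/q}\mapsto p^{\theta/q}z_j^{1/q}$ extends to a map $B_f\to B_{f_\theta}$ sending $f^s$ to $f_\theta^s$. This gives (1).

We prove (2). Let $i\le cq$ be a nonnegative integer. If $j\ge\lambda(cq-i)$, then $v_E(\bar f^i(x)^j)\ge q\ld(E)$, so $\bar f^i(x)^j\subseteq(x_1^q,\dots,x_n^q)$ by Theorem~\ref{HW}. Therefore each monomial of $\bar f^i$ with all exponents less than $q$ has degree greater than $n(q-1)-\lambda(cq-i)$.

Suppose that $f^s\in(x,p^a)B_f$ with $s<c$ and $a\le1$, and take $q$ with $sq\in\Z$. Let $\tilde f\in W[[x^{1/q}]]$ lift $\bar f^{1/q}$. Then $(f^{1/q}-\tilde f)^q\in pB_f$, so $f^{1/q}\equiv\tilde f\bmod p^{1/q}$ because $B_f$ is perfectoid. Thus $f^s$ lies in the ideal generated by the elements $p^{j/q}\tilde f^{sq-j}$. By the previous paragraph, modulo $(x,p)$ it lies in the ideal generated by the monomials $p^\sigma x^\gamma$ with
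\[
|\gamma|+\lambda\sigma\ge n-\delta,\qquad\text{where }\delta:=n/q+\lambda(c-s).
\]
Intersecting with $(x,p^a)$, we may also require $\sigma\ge a$. The image of such a monomial in $B_{f_\theta}$ is divisible by $p^{\sigma+\theta|\gamma|}$, and
\[
\sigma+\theta|\gamma|\ge(1-\lambda\theta)a+\theta(n-\delta).
\]
We conclude by letting $s\to c$, $q\to\infty$, and $a\to w_c(f)$.
\end{proof}

\section{Stability of the defect under perturbation}
In this section, we interpret the defect cohomologically and prove Theorem~\ref{rigid}, on which the uniformity of our results rests.

\subsection{The defect via cohomology}

\begin{notation}\label{not:F}
Let $P$ be $O\langle z\rangle$ or $O\langle z,t\rangle$, and let $S$ be the corresponding closed unit polydisc over $C$. In the first case we write $S=\D$. For $f\in P$, let $j\colon U_f=\{f\ne0\}\to S$ be the inclusion. Let $\cL_f$ be the sheaf on $U_f$ of functions $h$ with $|h||f|^c\le1$; it is locally isomorphic to $\cO^+$. For rational $a>0$ we set
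\[
\cF_{f,a}:=j_!(\cL_f/p^a).
\]
The section $1$ of $\cL_f/p^a$ vanishes where $|f|^c\le|p|^a$. It therefore extends to a global section $\mathbf 1_f$ of $\cF_{f,a}$, which defines a map $P/p^a\to R\Gamma(S,\cF_{f,a})$. Let
\[
\eta_{f,a}\in H^n_z(S,\cF_{f,a})
\]
be the image of $[1/z_1\cdots z_n]\in H^n_z(P/p^a)$.
\end{notation}

\begin{lemma}\label{affinoid}
Let $B$ be a $p$-torsion free perfectoid $P$-algebra with generic fiber $S_B$. Suppose that $y\in B$ has compatible $p$-power roots and $yB=fB$. Then
\[
R\Gamma(S_B,\cF_{f,a})\approx\colim_{s<c}B/p^a,
\]
where the transition map from $s$ to $s'$ is multiplication by $y^{s'-s}$. An element $b$ at stage $s$ corresponds to the section $y^{-s}b$.
\end{lemma}

\begin{proof}
Let $\mathcal G:=\colim_{s<c}\cO^+/p^a$, with the same transition maps. A section at stage $s$ dies at stage $s'$ on the neighborhood $\{|y|^{s'-s}\le|p|^a\}$ of $\{f=0\}$. Hence $\mathcal G=j_!j^*\mathcal G$. On $U_f$ the function $|y|$ is locally bounded below, so $\bigcup_sy^{-s}\cO^+\approx\cL_f$. Thus $\mathcal G\approx\cF_{f,a}$. Finally, cohomology on $S_B$ commutes with filtered colimits, and $R\Gamma(S_B,\cO^+/p^a)\approx B/p^a$.
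\end{proof}

\begin{lemma}\label{excision}
Let $\psi\colon S''\to S'$ be a morphism of spatial diamonds over $S$ that is an isomorphism over $U_f$. Then $R\Gamma(S',\cF_{f,a})\simeq R\Gamma(S'',\cF_{f,a})$.
\end{lemma}

\begin{proof}
Let $Z\subseteq S'$ be the zero locus of $f$. The sheaf $\cF:=\cF_{f,a}$ vanishes on every space over $Z$. The map $S''\sqcup Z\to S'$ is quasi-compact and surjective, hence a $v$-cover. So it suffices to show that $\cF\to R\psi_*\cF$ is an isomorphism after base change to $Z$ and to $S''$. Over $Z$ both sides are zero. Over $S''$ the map $\psi$ has a section. Its source is then covered by two subsheaves, the section and the zero locus of $f$, and the Mayer--Vietoris sequence gives the assertion.
\end{proof}

\begin{proposition}\label{dictionary}
For any factorization of $f\in P$, the following are equivalent.
\begin{enumerate}
\item The class $\eta_{f,a}$ is almost zero.
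\item For every rational $0\le a'<a$ there is $s<c$ with $f^s\in(z,p^{a'})B_f$.
\end{enumerate}
In particular, the defect of $f\in O\langle z\rangle$ does not depend on the factorization.
\end{proposition}

\begin{proof}
The map $S_{B_f}\to S$ is a $v$-cover. The terms of its \v Cech nerve are the generic fibers of rings obtained from $B_f$ by adjoining further systems of roots of the variables and of the $f_j$. Modulo $p^a$, these rings are flat over $P/p^a$ by Theorem~\ref{andre}. By Lemma~\ref{affinoid}, the groups $H^i_z(-,\cF_{f,a})$ of all the terms are almost zero for $i<n$. Hence
\[
H^n_z(S,\cF_{f,a})\longrightarrow H^n_z(S_{B_f},\cF_{f,a})\approx\colim_{s<c}H^n_z(B_f/p^a)
\]
is almost injective. The image of $\eta_{f,a}$ is represented at stage $s$ by $[f^s/z_1\cdots z_n]$. Since $z$ is a regular sequence on $B_f/p^a$, this element is killed by $p^{a-a'}$ exactly when $f^s\in(z,p^{a'})B_f$.
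\end{proof}

\subsection{A maximum principle}
For $g\in O\langle z\rangle$ and rational $\rho\ge0$, we set $T_\rho:=\{|g|\le|p|^\rho\}\subseteq\D$.

\begin{definition}
Let $M$ be a positive integer. We say that $g$ has \emph{tubular depth at most $M$} if there is $\rho$ with $1/c\le\rho\le M$ such that the restriction map
\[
H^{n-1}_z(T_\rho,\cF_{g,a})\longrightarrow H^{n-1}_z(T_M,\cF_{g,a})
\]
is almost zero for all $0<a\le1$.
\end{definition}

\begin{theorem}\label{rigid}
Suppose that $g\in O\langle z\rangle$ has tubular depth at most $M$. Then $w_c(f)\le w_c(g)$ for every $f\in O\langle z\rangle$ with $f\equiv g\bmod p^{M+2}$.
\end{theorem}

\begin{proof}
Set $F:=f+t(g-f)/p\in O\langle z,t\rangle$. It specializes to $f$ at $t=0$ and to $g$ at $t=p$, and $F\equiv g\bmod p^{M+1}$.

\begin{claim}\label{cl:family}
For every rational $0<a<w_c(g)$, the class $\eta_{F,a}$ is almost zero.
\end{claim}

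\begin{proof}[Proof of the claim]
Write $R\Gamma(\D,T)$ for the fiber of $R\Gamma(\D,\cF_{g,a})\to R\Gamma(T,\cF_{g,a})$. Since $c\rho\ge a$, the section $\mathbf 1_g$ vanishes on $T_\rho$. So it lies in $H^0(\D,T_\rho)$ and defines, as in Notation~\ref{not:F}, classes $\eta_\rho\in H^n_z(\D,T_\rho)$ and $\eta_M\in H^n_z(\D,T_M)$ with $\eta_\rho\mapsto\eta_M\mapsto\eta_{g,a}$.

By Proposition~\ref{dictionary}, $\eta_{g,a}$ is almost zero. Hence, for every $\delta>0$, the class $p^\delta\eta_\rho$ is the boundary of an element of $H^{n-1}_z(T_\rho,\cF_{g,a})$. The hypothesis on $g$ now shows that $\eta_M$ is almost zero.

Let $S$ be the polydisc with coordinates $z,t$. It is covered by the open sets $T:=\{|g|\le|p|^M\}$ and $V:=\{|g|\ge|p|^M\}$. Thus the cohomology of the pair $(S,T)$, with any coefficients, is that of $(V,V\cap T)$. On $V$ we have $|F|=|g|$, so $\cF_{F,a}=\cF_{g,a}$ and $\mathbf 1_F=\mathbf 1_g$ there. Moreover, $\mathbf 1_F$ vanishes on $T$. Therefore the composite
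\[
H^n_z(\D,T_M)\to H^n_z(S,T;\cF_{g,a})\simeq H^n_z(S,T;\cF_{F,a})\to H^n_z(S,\cF_{F,a})
\]
sends $\eta_M$ to $\eta_{F,a}$.
\end{proof}

Suppose that $w_c(f)>w_c(g)$. Then $f^{s_0}\in(z,p^{a_0})B_f$ for some $s_0<c$ and some $a_0$ with $w_c(g)<a_0\le1$. The universal property gives a map from $B_f$ to the $p$-adic completion of $B_F/(t^{1/p^\infty})$. Hence there is $\gamma>0$ such that
\[
F^{s_0}\in(z,p^{a_0},t^\gamma)B_F.
\]
Let $a<w_c(g)$ be a positive rational number, or let $a=0$ if $w_c(g)=0$. By Claim~\ref{cl:family} and Proposition~\ref{dictionary}, there is $s$ with $s_0\le s<c$ and $F^s\in(z,p^a)B_F$. By flatness,
\[
F^s\in(z,p^a)B_F\cap(z,p^{a_0},t^\gamma)B_F=(z,p^{a_0},p^at^\gamma)B_F.
\]
We apply the map $B_F\to B_g$ given by $t^{1/q}\mapsto p^{1/q}$ and obtain
\[
w_c(g)\ge\min\{a_0,a+\gamma\}.
\]
Since $\gamma$ does not depend on $a$, letting $a\to w_c(g)$ gives a contradiction.
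\end{proof}

\section{Case of functions with a tame resolution}
In this section, we bound the tubular depth and the defect of a function in terms of the multiplicities on a log resolution. We fix an integer $e\ge1$ with $ec\in\Z$.

\begin{definition}\label{def:model}
A \emph{model} over a ring $\Lambda$ consists of the following data.
\begin{itemize}
\item An affine scheme $\cX$ with an \'etale map to $\Spec\Lambda[\tau,z]$ that is an isomorphism over $\tau=0$, and a function $G$ on $\cX$.
\item A projective morphism $\varphi\colon\cY\to\cX$ that is an isomorphism over $\tau G\ne0$, with $\cY$ smooth over $\Lambda$.
\item A relative simple normal crossing divisor $E=\sum E_j$ on $\cY$, supporting a $\varphi$-ample divisor, such that
\[
\dv(\tau)=\sum m_jE_j,\quad\dv(G)=\sum u_jE_j,\quad K_{\cY/\cX}=\sum k_jE_j,\quad m_j+u_j>0.
\]
\end{itemize}
We require that $(n+1)!$ and all nonzero $m_j$ be units in $\Lambda$. For integers $\mu\ge1$ and $\kappa\ge0$, the model has \emph{type $(\mu,\kappa)$} if
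\begin{equation}\label{eq:type}
u_j\le\mu\qquad\text{and}\qquad cu_j\le k_j+1+(\kappa-1)m_j\qquad\text{for all }j.
\end{equation}
We call $j$ \emph{vertical} if $m_j>0$ and \emph{horizontal} otherwise.
\end{definition}

\begin{notation}\label{not:model}
We fix a model of type $(\mu,\kappa)$ over $W$ and an integer $N\ge1$, and set $\varpi:=p^{1/N}$. Let $Y\to X$ be obtained from $\varphi$ by setting $\tau=\varpi$, that is, by restricting to the divisor $\tau^N=p$. The $p$-adic completion of $X$ is $\Spf W[\varpi]\langle z\rangle$, so $G$ gives an element $g\in O\langle z\rangle$. Let $\fY$ be the $p$-adic completion of $Y$ and $\fY_C$ its generic fiber over $C$. By Lemma~\ref{excision}, the cohomology of $\cF_{g,a}$ on $T_\rho$ can be computed on the preimage of $T_\rho$ in $\fY_C$.
\end{notation}

\subsection{Computation on charts}
The \'etale site of $\fY$ has a basis of \emph{charts} $\fV=\Spf Q$, where $Q$ is $p$-completely \'etale over
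\[
Q_0=W[\varpi][y_0,\dots,y_l,y_{l+1}^{\pm1},\dots,y_n^{\pm1}]/(y^m-\varpi).
\]
Here $y_0,\dots,y_l$ define components of $E$, and $g$ is a unit times $y^u$. The vectors $m,u\in\Z^{n+1}$ record the multiplicities, with $m_0>0$ and $m_j=u_j=0$ for $j>l$. The unit in $\tau=(\text{unit})y^m$ has been absorbed into $y_0$, which is possible because $p\nmid m_0$. The words vertical and horizontal refer to indices $j\le l$.

Let $V_\rho$ be the locus $|g|\le|p|^\rho$ in the generic fiber of $\fV$ over $C$. Consider the polyhedron
\[
\Pi_\rho:=\{\xi\in\mathbb R_{\ge0}^{n+1}\mid\xi_j=0\text{ for }j>l,\ \langle m,\xi\rangle=1/N,\ \langle u,\xi\rangle\ge\rho\}.
\]
If it is empty, so is $V_\rho$. Otherwise we set $h_\rho(\alpha):=\min_{\xi\in\Pi_\rho}\langle\alpha,\xi\rangle$ for vectors $\alpha$ with nonnegative horizontal entries. Let
\[
\Xi:=(\Z\oplus\Z[1/p]^n)/\Z m,\qquad\Xi_+:=\{\alpha\in\Xi\mid\alpha_j+cu_j>0\text{ for all horizontal }j\}.
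\]
For $\alpha\in\Xi_+$ we put $\mathbf e_{\alpha,\rho}:=p^{-h_\rho(\alpha+cu)}y^\alpha$. This does not depend on the representative of $\alpha$.

\begin{lemma}\label{chart}
If $\Pi_\rho\ne\emptyset$, then
\[
R\Gamma(V_\rho,\cF_{g,a})\approx Q\otimes_{Q_0}\bigoplus_{\alpha\in\Xi_+}\mathrm{Kos}(O/p^a;\zeta^{\alpha_1}-1,\dots,\zeta^{\alpha_n}-1)\,\mathbf e_{\alpha,\rho},
\]
compatibly with changes of $a$ and $\rho$. Here $\mathrm{Kos}$ is the cohomological Koszul complex.
\end{lemma}

\begin{proof}
Let $\tilde V\to V_\rho$ be the $v$-cover obtained by extracting all $p$-power roots of $y_1,\dots,y_n$. It is the generic fiber of $B=Q\widehat\otimes_{Q_0}B_0$, where $B_0$ is the completed direct sum of the lines $O\cdot p^{-h_\rho(\alpha)}y^\alpha$ over all $\alpha\in\Xi$ with nonnegative horizontal entries. Since $p\nmid m_0$, the group $\Xi$ is uniquely $p$-divisible. As $h_\rho(p\alpha)=ph_\rho(\alpha)$, the ring $B_0$ is perfectoid, and hence so is $B$. Lemma~\ref{affinoid}, applied to $y^u$, gives
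\[
R\Gamma(\tilde V,\cF_{g,a})\approx\colim_{s<c}y^{-su}B/p^a\approx Q\otimes_{Q_0}\bigoplus_{\alpha\in\Xi_+}(O/p^a)\,\mathbf e_{\alpha,\rho}.
\]
The group $\Gamma=\Z_p(1)^n$ acts on $\tilde V$, and its $j$-th generator multiplies $y^\alpha$ by $\zeta^{\alpha_j}$. The map from $\tilde V\times\Gamma^i$ to the $i$-th term of the \v Cech nerve of $\tilde V\to V_\rho$ is an isomorphism over $g\ne0$. By Lemmas~\ref{excision} and~\ref{affinoid}, $R\Gamma(V_\rho,\cF_{g,a})$ is almost the continuous $\Gamma$-cohomology of the displayed discrete module. This is the stated Koszul complex.
\end{proof}

\subsection{The tubular depth}

\begin{proposition}\label{tube}
In Notation~\ref{not:model}, $g$ has tubular depth at most $M:=\mu+e+2ne\mu$.
\end{proposition}

\begin{proof}
Let $\rho>\mu$, $\rho':=\rho+2e\mu$, and $a\le1$. We first show that on every chart the restriction $H^i(V_\rho,\cF_{g,a})\to H^i(V_{\rho'},\cF_{g,a})$ is almost zero for all $i$.

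For $\xi\in\Pi_0$, the vertical indices contribute at most $\mu/N<\rho$ to $\langle u,\xi\rangle$. So $V_\rho$ is empty if no index is horizontal. Otherwise, minimizing first over the horizontal entries of $\xi$, we find for $\alpha\in\Xi_+$ that
\[
\delta:=h_{\rho'}(\alpha+cu)-h_\rho(\alpha+cu)=2e\mu\min_{j\text{ horizontal}}\frac{\alpha_j+cu_j}{u_j}.
\]
The restriction sends $\mathbf e_{\alpha,\rho}$ to $p^\delta\mathbf e_{\alpha,\rho'}$. Let $j$ attain the minimum, and let $q$ be the denominator of $\alpha_j$. Then $\alpha_j+cu_j\ge1/(eq)$, so $\delta\ge2/q$. If $q=1$, then $p^\delta=0$ in $O/p^a$. If $q>1$, then $\zeta^{\alpha_j}-1$ divides $p^\delta$. In both cases $p^\delta$ kills the cohomology of the Koszul complex indexed by $\alpha$. Our assertion now follows from Lemma~\ref{chart} and the flatness of $Q/p$ over $Q_0/p$.

Let $\nu_\rho$ be the projection from the $v$-site of the preimage of $T_\rho$ to the \'etale site of $\fY$. There is a first quadrant spectral sequence
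\[
H^i_z(\fY,R^j\nu_{\rho*}\cF_{g,a})\Longrightarrow H^{i+j}_z(T_\rho,\cF_{g,a}).
\]
It filters $H^{n-1}_z(T_\rho,\cF_{g,a})$ with $n$ graded pieces, and restriction from $\rho$ to $\rho'$ is almost zero on each piece. Hence a composite of $n$ such restrictions is almost zero. It remains to start at $\rho=\mu+e$, which is at least $1/c$.
\end{proof}

\subsection{The defect}
For $s\in[0,1)\cap\Q$ we define an effective divisor on $\cY$ by
\[
D_s:=\sum_{j\text{ vertical}}\lfloor sm_j+cu_j\rfloor E_j+\sum_{j\text{ horizontal}}(\lceil cu_j\rceil-1)E_j.
\]
Let $\Omega^j$ be the $j$-th exterior power of $\Omega^1_{\cY/W}(\log E)/\cO_\cY\,d\log\tau$. It is locally free near $\tau=0$. We use the same symbols for restrictions to $Y$ and to $\cY_k$. On a chart, $\Omega^1$ has the basis $d\log y_1,\dots,d\log y_n$. Set $\n:=(\tau,z)$.

\begin{lemma}\label{vanishing}
We have $H^i_\n(Y,\Omega^j(D_s))=0$ for $i+j\le n$.
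\end{lemma}

\begin{proof}
Let $H_0$ be a $\varphi$-ample divisor supported on $E$. For rational $0<\delta_1\ll\delta_2\ll\delta_3\ll1$, set
\[
H:=\delta_1H_0-(c-\delta_2)\dv(G)-(s+\delta_3)\dv(\tau).
\]
Then $H$ is ample and $\lfloor-H\rfloor=D_s$. Theorem~\ref{KAN} applies to the $(n+1)$-dimensional scheme $\cY_k$. By local duality it gives
\[
H^i_\n\bigl(\cY_k,\Omega^j_{\cY_k}(\log E)(D_s)\bigr)=0\qquad(i+j\le n).
\]
Near $\tau=0$ there are exact sequences $0\to\Omega^{j-1}\to\Omega^j_{\cY_k}(\log E)\to\Omega^j\to0$. Induction on $j$ yields $H^i_\n(\cY_k,\Omega^j(D_s))=0$ for $i+j\le n$. Hence $H^i_\n(\cY_k,\Omega^j(D_s)/\tau)=0$ for $i+j<n$.

The subscheme $\tau=0$ of $\cY_k$ is also the subscheme $\varpi=0$ of $Y$. Therefore $\varpi$ acts injectively on $H^i_\n(Y,\Omega^j(D_s))$ for $i+j\le n$. This module is $\varpi$-power torsion, so it vanishes.
\end{proof}

\begin{theorem}\label{bound}
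In Notation~\ref{not:model}, we have
\[
w_c(g)\le\frac\kappa N+\frac n{p-1}.
\]
\end{theorem}

\begin{proof}
Let $e'$ be the product of $e$ and all nonzero $m_j$. We define a sheaf of meromorphic functions on $Y$, with coefficients in $O$, by
\[
\cN:=O\otimes_{W[\varpi^{1/e'}]}\bigoplus_{i=0}^{e'-1}\varpi^{i/e'}\cO_Y(D_{i/e'}).
\]
On a chart we have $h_0(\alpha+cu)=\min_{j\text{ vertical}}(\alpha_j+cu_j)/(Nm_j)$. For integral $\alpha\in\Xi_+$ this lies in $\frac1{Ne'}\Z$, and $y^\alpha$ is a section of $\cO_Y(D_s)$ on $\Spec Q_0$ exactly when $s/N+h_0(\alpha+cu)\ge0$. So $\cN$ is locally the pullback of the $Q_0$-module $\bigoplus O\,\mathbf e_{\alpha,0}$, the sum being over integral $\alpha\in\Xi_+$. Let $\widehat\cN$ be its $p$-adic completion. Completion does not change $H^*_\n$.

Let $\nu$ be the projection from the $v$-site of $\fY_C$ to the \'etale site of $\fY$, and set $\cC:=R\varprojlim_aR\nu_*\cF_{g,a}$. The cone of $p^a$ on $\cC$ is $R\nu_*\cF_{g,a}$.

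\begin{claim}\label{cl:HT}
In the almost category there are surjections $\cH^j(\cC)\to\widehat\cN\otimes\Omega^j$ whose kernels are killed by $\zeta_p-1$. For $j=0$ the map is an isomorphism.
\end{claim}

\begin{proof}[Proof of the claim]
Let $\fV$ be a chart. We take the limit over $a$ in Lemma~\ref{chart} with $\rho=0$ and separate the integral exponents from the others. The integral exponents give a complex with zero differential, whose degree $j$ term is $\widehat\cN(\fV)\otimes\bigwedge^j\Z^n$. Over $g\ne0$, the basis of $\Z^n$ corresponds to the Kummer classes of $y_1,\dots,y_n$. For a non-integral $\alpha$, some $\zeta^{\alpha_j}-1$ divides $\zeta_p-1$, and $j$ can be chosen to depend only on $\alpha$ modulo integral exponents. So $\zeta_p-1$ is null-homotopic on the second summand. That summand has no $H^0$, because its terms are torsion free.

Now restrict to $V_0\cap U_g$, map $\cL_g$ to $\cO$, and apply the Hodge--Tate map. This gives
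\[
H^j(\fV,\cC)\longrightarrow\Gamma(V_0\cap U_g,\Omega^j_{U_g}),
\]
naturally in $\fV$ and independently of the coordinates. It kills the second summand, which is torsion. Since Kummer classes go to the forms $d\log y_j$, it maps the first summand isomorphically onto $(\widehat\cN\otimes\Omega^j)(\fV)$. The claim follows by sheafifying.
\end{proof}

By Lemma~\ref{vanishing}, $H^{n-j}_\n(\fY,\widehat\cN\otimes\Omega^j)=0$. So $H^{n-j}_\n(\fY,\cH^j(\cC))$ is almost killed by $\zeta_p-1$ for $1\le j\le n$. In the hypercohomology spectral sequence, these $n$ groups are the only sources of differentials into $H^{n+1}_\n(\fY,\cH^0(\cC))$. Hence the kernel of
\[
H^{n+1}_\n(Y,\cN)\longrightarrow H^{n+1}_\n(\fY,\cC)
\]
is almost killed by $(\zeta_p-1)^n$.

Let $0<a<w_c(g)$ be rational, and let $\xi:=[1/(p^az_1\cdots z_n)]\in H^{n+1}_\n(X,\cO_X)\otimes_{W[\varpi]}O$. Its annihilator in $O$ is $p^aO$. Its image in $H^{n+1}_\n(\fY,\cC)$ is, up to sign, the boundary of $\eta_{g,a}$, and this is almost zero by Proposition~\ref{dictionary}. So the image of $(\zeta_p-1)^n\xi$ in $H^{n+1}_\n(Y,\cN)$ is almost zero.

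Finally, \eqref{eq:type} gives $D_s\le K_{\cY/\cX}+\kappa\dv(\tau)$ for $0\le s<1$. Indeed, $sm_j+cu_j<k_j+1+\kappa m_j$ for vertical $j$, and $\lceil cu_j\rceil-1\le k_j$ for horizontal $j$. Thus $\varpi^\kappa$ maps $\cN$ into $\cO_Y(K_{\cY/\cX})\otimes O$. The trace $R\varphi_*\cO_\cY(K_{\cY/\cX})\to\cO_\cX$ is a left inverse of the natural map from $\cO_\cX$, and it remains so on the divisor $\tau^N=p$. Therefore multiplication by $\varpi^\kappa$ on $H^{n+1}_\n(X,\cO_X)\otimes O$ factors through $H^{n+1}_\n(Y,\cN)$. It follows that $\varpi^\kappa(\zeta_p-1)^n\xi$ is almost zero, which means $a\le\kappa/N+n/(p-1)$.
\end{proof}

\section{Log canonicity versus perfectoid purity}
In this section, we let the prime vary and prove the main theorems.

\subsection{Limits of singularities}

\begin{notation}\label{not:limit}
Let $k_i$ be algebraically closed fields of characteristics $p_i\to\infty$, and set $W_i:=W(k_i)$ and $A_i:=W_i[[x]]$. We fix a nonprincipal ultrafilter. ``For most $i$'' means for all $i$ in a member of it, and limits of real numbers are taken along it.

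The ultraproduct $\K$ of the $k_i$ is algebraically closed of characteristic zero. The ultraproduct of the $W_i$ is a henselian local $\Q$-algebra with residue field $\K$, so we can fix a coefficient field in it. Each finitely generated subring $\Lambda\subseteq\K$ then comes with homomorphisms $\Lambda\to W_i$ for most $i$.

Write $\pi$ for the sequence $(p_i)$. For each $L$, the ultraproduct of the rings $A_i/\m^L$ is $\K[\pi,x]/(\pi,x)^L$. Hence a sequence $f_i\in A_i$ has a \emph{limit} $f_\infty\in\K[[\pi,x]]$. It is characterized as follows: for every $L$, its truncation modulo $(\pi,x)^L$ specializes to $f_i\bmod\m^L$ for most $i$. We write $\bar f_\infty\in\K[[x]]$ for its reduction modulo $\pi$.
\end{notation}

\begin{lemma}\label{transfer}
Let $E$ be a prime divisor over $\K[[\pi,x]]$ centered at the closed point. For most $i$ there is a prime divisor $E_i$ over $A_i$ with $\ld(E_i)=\ld(E)$ and $v_{E_i}(\m)=v_E((\pi,x))$, such that
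\[
\lim v_{E_i}(h_i)=v_E(h_\infty)
\]
for every sequence $h_i\in A_i$. The same holds for $\K[[x]]$ and $k_i[[x]]$.
\end{lemma}

\begin{proof}
Divisors centered at the closed point, and their log discrepancies, are unchanged by completion. So there is a smooth affine variety $U\to\Spec\K[\pi,x]$ on which $E=\dv(y)$ is smooth, such that the map is an open immersion off $E$. We may assume that $(\pi,x)\cO_U$ and the Jacobian ideal are generated by powers of $y$.

We spread this out over a finitely generated $\Lambda\subseteq\K$, base change to $W_i$, and impose $\pi=p_i$. The quotient of the resulting scheme by $y$ is $E_{k_i}$. Its local ring at the generic point of $E_{k_i}$ is a discrete valuation ring with uniformizer $y$, birational over $W_i[x]$. This defines $E_i$, and the orders of the maximal ideal and of the Jacobian are unchanged.

A nonzero polynomial over $\K$ is a power of $y$ times a function that does not vanish identically on $E$, and such an expression spreads out. Applying this to truncations of $h_\infty$ gives the limit formula. For $\K[[x]]$ we base change to $k_i$ instead.
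\end{proof}

By (L1) and Lemma~\ref{transfer}, a limit of lc pairs with fixed nonnegative exponents is lc.

\begin{theorem}\label{main}
Let $f_i\in A_i$ be a sequence of elements with factorizations.
\begin{enumerate}
\item If $(\K[[\pi,x]],f_\infty^c\pi^b)$ is lc for a rational $0<b\le1$, then $\lim w_c(f_i)\le1-b$.
\item If $(\K[[x]],\bar f_\infty^c)$ is lc, then $w_c(f_i)<(n+1)/p_i$ for most $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume the hypothesis of (1), and let $N\ge1$ be an integer with $Nb\in\Z$. We claim that
\begin{equation}\label{eq:main}
w_c((f_i)_{1/N})\le1-b+\frac nN+\frac n{p_i-1}\qquad\text{for most }i.
\end{equation}
Set $\widehat G:=f_\infty(\tau^N,\tau z)\in\K[z][[\tau]]$ and $\kappa:=N(1-b)+n$. The crepant pullback of our pair under $\pi=\tau^N$ is $f_\infty^c\tau^{1-N(1-b)}$. The chart $x=\tau z$ of the blowup of the closed point has relative canonical divisor $n\dv(\tau)$, and its $\tau$-adic completion is $\K[z][[\tau]]$. By (L1), the pair $(\K[z][[\tau]],\widehat G^c\tau^{1-\kappa})$ is lc.

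Let $\mu$ be given by Proposition~\ref{approx} in the appendix. Define $M$ as in Proposition~\ref{tube}, and set $L:=N(M+2)$. Since $\mu$ does not depend on the order of approximation, there is a model over $\K$ of type $(\mu,\kappa)$ with $G\equiv\widehat G\bmod\tau^L$. It spreads out to a finitely generated subring of $\K$, and so gives a model of the same type over $W_i$ for most $i$. The function $g_i$ of Notation~\ref{not:model} satisfies $g_i\equiv(f_i)_{1/N}\bmod p_i^{M+2}$ for most $i$. By Proposition~\ref{tube}, Theorem~\ref{rigid}, and Theorem~\ref{bound},
\[
w_c((f_i)_{1/N})\le w_c(g_i)\le\frac\kappa N+\frac n{p_i-1}.
\]
This is \eqref{eq:main}. Assertion (1) follows from Proposition~\ref{zoom}(1) by letting $N\to\infty$.

We prove (2). Let $t$ be the largest number such that $(\K[[x]],\bar f_\infty^c\cdot(x)^t)$ is lc. It is a rational number in $[0,n]$, computed by a divisor $E$ centered at the closed point. Let $h$ be a product of $n$ general linear forms over $\K$, with specializations $h_i\in A_i$. By (L3), the pair $(\K[[x]],\bar f_\infty^ch^{t/n})$ is lc.

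Write $c=e_1c'$ and $t/n=e_2c'$ with $c'>0$ and integers $e_1,e_2$. The definition of the defect gives $w_c(f_i)\le w_{c'}(f_i^{e_1}h_i^{e_2})$. Replacing $(f_i,c)$ by $(f_i^{e_1}h_i^{e_2},c')$, we may therefore assume that $\ld(E)=cv_E(\bar f_\infty)$.

Set $\lambda:=v_E(\bar f_\infty)/v_E((x))$, and choose $N>\max\{n,\lambda\}$ with $n/(1-\lambda/N)<n+\frac12$. By (L2), \eqref{eq:main} holds with $b=1$, and its right-hand side is less than $1$ for most $i$. By Lemma~\ref{transfer}, Proposition~\ref{zoom}(2) applies to $f_i$ with $\theta=1/N$ for most $i$. Together they give
\[
\frac nN+\Bigl(1-\frac\lambda N\Bigr)w_c(f_i)\le\frac nN+\frac n{p_i-1}.
\]
Hence $w_c(f_i)<(n+\frac12)/(p_i-1)<(n+1)/p_i$ for most $i$.
\end{proof}

\subsection{Proofs of the main theorems}
In each proof we assume that there are counterexamples with $p_i\to\infty$ and use Notation~\ref{not:limit}.

\begin{proof}[Proof of Theorem~\ref{C}]
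In case (1), the limit pair $(\K[[x]],\bar f_\infty^c)$ is lc. Theorem~\ref{main}(2) and Proposition~\ref{fedder}(1) give a contradiction.

In case (2), the counterexamples satisfy $\varepsilon\le b_i\le1$, and $w_c(f_i)\ge1-b_i+\varepsilon$ by Proposition~\ref{fedder}(1). Choose a rational $b$ with $\lim b_i-\varepsilon<b<\lim b_i$. Then $(\K[[\pi,x]],f_\infty^c\pi^b)$ is lc while $\lim w_c(f_i)>1-b$. This contradicts Theorem~\ref{main}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $R_i$ be the counterexamples. We embed each singularity minimally, in codimension $r$ in $n=d+r$ variables. Its ideal lies in $(x)^2$, so Theorem~\ref{IR}, applied to the blowup of the origin, gives $2r\le n$. Hence $n\le2d$, and we may assume that $n$ and $r$ do not depend on $i$. Since $R_i$ is complete and $p_i$-torsion free, we can write $R_i=A_i/(f_{1,i},\dots,f_{r,i})$.

Set $I:=(\bar f_{1,\infty},\dots,\bar f_{r,\infty})$. By Theorem~\ref{IR}, Lemma~\ref{transfer}, and (L1), the pair $(\K[[x]],I^r)$ is lc. A general matrix in $\mathrm{GL}_r(\K)$ specializes to $\mathrm{GL}_r(W_i)$ for most $i$. After changing generators by this matrix, (L3) shows that $f_i:=f_{1,i}\cdots f_{r,i}$ satisfies the hypothesis of Theorem~\ref{main}(2) with $c=1$. Thus $w_1(f_i)<(2d+1)/p_i<1$ for most $i$. Proposition~\ref{fedder}(2), with $e=1$ and $h=1$, shows that $R_i$ is perfectoid pure with threshold at least $1-w_1(f_i)$. This is a contradiction.
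\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
In both cases $R$ is normal and Gorenstein. We treat (2) first, keeping the notation of the previous proof. Now $\ld(E)>rv_E(I)$ for every $E$ centered at the closed point. Hence $(\K[[x]],I^r(x)^{1/e})$ is lc for some integer $e\ge1$. By (L3), Theorem~\ref{main}(2) applies to $(f_{1,i}\cdots f_{r,i})^eh_i$ and $c=1/e$, where $h_i$ comes from a general linear form over $\K$.

Fix $i$ for which its conclusion holds and $(n+1)/p_i<1/e$, and drop the index. By Proposition~\ref{fedder}(2), there are $\beta,s\in\Z[1/p]\cap(0,1)$ with $\beta+s>1$ such that $R\to R_\infty$, $1\mapsto p^\beta h^s$, is pure. Let $B$ be an absolutely integrally closed extension of $R_\infty$ as in Theorem~\ref{andre}. Let $\eta$ generate the socle of $H^{d+1}_\m(R)$, and let $J\subseteq B$ be the annihilator of its image in $H^{d+1}_\m(B)$. Then $\m B\subseteq J$ and $p^\beta h^s\notin J$.

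Since $R$ is not perfectoid BCM-regular, Theorem~\ref{disc}(2) applies to $\eta$. Each ring $(R\otimes_{A_0}A_{0,\infty})_{\mathrm{perfd}}$ maps to $B$, so $J$ contains compatible $p$-power roots of every discriminant. By Theorem~\ref{disc}(1), there are discriminants $g_1,\dots,g_l$ with only finitely many common zeros in $\Spec R[1/p]$. These zeros are closed points, with residue fields finite over $W[1/p]$. Let $B'$ be the $p$-adic completion of $B/(g_1^{1/p^\infty},\dots,g_l^{1/p^\infty})$. To reach a contradiction it suffices to show that $p^\beta h^s\in(p,h)B'$.

The ring $B'$ is perfectoid, hence reduced, and $h$ is algebraic over $W[1/p]$ in $B'[1/p]$. So $B'[1/p]$ is a finite product of $C$-algebras, on each of which $h$ is a constant. On each factor,
\[
|p^\beta h^s|\le|p|^{\beta+s-1}\max\{|p|,|h|\}.
\]
Hence, for small $\delta>0$, we can write $p^{\beta-\delta}h^s=pb_1+hb_2$ with $b_1,b_2\in B'[1/p]$ topologically nilpotent. Such elements lie in the image of $B'$, and the $p$-power torsion of $B'$ is almost zero. Multiplying by $p^\delta$ gives $p^\beta h^s\in(p,h)B'$, as required.

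In case (1), the proof of Theorem~\ref{A} gives $p^\beta\notin J$ for some $\beta>0$. The same construction now has $B'[1/p]=0$. So $p^\beta=0$ in $B'$, which is again a contradiction.
\end{proof}

\subsection{Ramified bases}

\begin{corollary}\label{ramified}
For all $d,e\ge1$ there is $p_0(d,e)$ with the following property. Let $V$ be a totally ramified extension of $W$ of degree $e$, where $p>p_0(d,e)$. Let $R$ be a complete Noetherian local ring, flat over $V$, whose closed fiber is the completion of a $d$-dimensional semi-log canonical local complete intersection over $k$ at a closed point. Then $R$ is perfectoid pure.
\end{corollary}

\begin{proof}
Write $V=W[[x_0]]/(f_0)$, where $f_0=p-ux_0^e$ for a unit $u$, and $R=W[[x_0,x]]/(f_0,\dots,f_r)$. Take a sequence of counterexamples. As in the proof of Theorem~\ref{A}, we may assume that the number of variables is constant and that the limit of $f_1\cdots f_r$ defines an lc pair modulo $(\pi,x_0)$. On the regular divisor $f_{0,\infty}=0$ we have $\frac1e\dv(\pi)=\dv(x_0)$. Applying (L2) twice, we see that the pair given by $(f_0\cdots f_r)_\infty\,\pi^{1/e}$ is lc. By Theorem~\ref{main}(1), the defect $w_1(f_0\cdots f_r)$ is less than $1$ for most $i$. Proposition~\ref{fedder}(2) gives a contradiction.
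\end{proof}

\begin{example}
The bound in Corollary~\ref{ramified} must depend on $e$. Let $p\equiv2\bmod3$ and $R_1:=\Z_p[[x,y,z]]/(x^3+y^3+z^3)$, and let $R$ be its completed base change to $W[p^{1/p}]$. The map $R_1\to R$, $1\mapsto p^{1-1/p}$, is pure. If $R$ were perfectoid pure, we would get $\ppt(R_1;\dv(p))\ge1-1/p$. But this threshold equals $1-p/(p^2-1)$ by \cite{Yos1}.
\end{example}

\appendix
\section{Approximation of a log resolution}
In this appendix, we construct the models used in Theorem~\ref{main}. What matters is that $\mu$ is chosen before $L$.

\begin{proposition}\label{approx}
Let $\K$ be an algebraically closed field of characteristic zero and $\widehat S:=\K[z][[\tau]]$. Let $\widehat G\in\widehat S$ and $\kappa\in\Z_{\ge0}$ be such that $(\widehat S,\widehat G^c\tau^{1-\kappa})$ is lc. Then there is $\mu$ such that, for every $L\ge2$, there is a model over $\K$ of type $(\mu,\kappa)$ with $G\equiv\widehat G\bmod\tau^L$.
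\end{proposition}

\begin{proof}
The ring $\widehat S$ is excellent and regular. By \cite{Temkin}, there is a projective log resolution $\widehat Y\to\Spec\widehat S$ of $\tau\widehat G$ that is an isomorphism over $\tau\widehat G\ne0$. Let $\widehat E_j$ be the components of $\dv(\tau\widehat G)$ on $\widehat Y$, and define $m_j,u_j,k_j$ as in Definition~\ref{def:model}. Take $\mu\ge1$ with $\mu\ge u_j$ for all $j$. Log canonicity gives \eqref{eq:type}.

Since $\widehat Y$ is regular and birational over $\widehat S$, it has a finite cover by affine schemes
\[
\Spec\widehat S[w_1,\dots,w_l]/(P_1,\dots,P_l)
\]
with equally many variables and equations. We may assume that each $\widehat E_j$ has an equation $y_j$ on each of them. Then
\begin{equation}\label{eq:units}
\tau=(\text{unit})\prod y_j^{m_j},\quad\widehat G=(\text{unit})\prod y_j^{u_j},\quad\det(\partial P/\partial w)=(\text{unit})\prod y_j^{k_j}.
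\end{equation}
All of these data are finitely presented: the projective scheme, the subschemes $\widehat E_j$, the cover with its presentations, the identities \eqref{eq:units}, and the isomorphism over $\tau\widehat G\ne0$. So they descend to a finitely generated $\K[\tau,z]$-subalgebra $S_1\subseteq\widehat S$ containing $\widehat G$.

We apply Artin approximation for the henselization of $\K[\tau,z]$ along $(\tau)$ \cite[Tag~0AH5]{stacks}: a solution in $\widehat S$ of a finite system of polynomial equations is congruent modulo $\tau^L$ to a solution in the henselization. This gives a scheme $\cX$ as in Definition~\ref{def:model} and a $\K[\tau,z]$-algebra map $S_1\to\cO(\cX)$ that agrees with the inclusion modulo $\tau^L$. By base change we obtain $G$, $\varphi\colon\cY\to\cX$, and $E_j$. Modulo $\tau^L$ they coincide with the original data.

Let $y$ be a closed point of $\cY$ with $\tau(y)=0$. The presentations show that $\dim\cO_{\cY,y}\ge n+1$. Since $L\ge2$, the cotangent space of $\cY$ at $y$ equals that of $\widehat Y$. It has dimension $n+1$, and the $y_j$ vanishing at $y$ are linearly independent in it. So $\cY$ is smooth and $\sum E_j$ has simple normal crossings along $\tau=0$.

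The locus where this fails has closed image in $\cX$, disjoint from $\tau=0$. We remove it by inverting a function congruent to $1$ modulo $\tau$. Then $\varphi$ is birational, and \eqref{eq:units} shows that the multiplicities are still $m_j,u_j,k_j$. Finally, if $H$ is $\varphi$-ample, then $H-\varphi^*\varphi_*H$ is $\varphi$-ample and supported on $\sum E_j$.
\end{proof}

\begin{thebibliography}{CLMST22}
\bibitem[BMP+24]{p-pure} B.~Bhatt, L.~Ma, Z.~Patakfalvi, K.~Schwede, K.~Tucker, J.~Waldron, J.~Witaszek, \emph{Perfectoid pure singularities}, arXiv:2409.17965.
\bibitem[BMS18]{BMS} B.~Bhatt, M.~Morrow, P.~Scholze, \emph{Integral $p$-adic Hodge theory}, Publ. Math. IH\'ES \textbf{128} (2018).
\bibitem[BS22]{BS} B.~Bhatt, P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022).
\bibitem[CLMST22]{CLMST} H.~Cai, S.~Lee, L.~Ma, K.~Schwede, K.~Tucker, \emph{Perfectoid signature, perfectoid Hilbert--Kunz multiplicity, and an application to local fundamental groups}, arXiv:2209.04046.
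\bibitem[CTW18]{CTW} P.~Cascini, H.~Tanaka, J.~Witaszek, \emph{Klt del Pezzo surfaces which are not globally $F$-split}, arXiv:1601.03578.
\bibitem[dFEM10]{dFEM10} T.~de Fernex, L.~Ein, M.~Musta\c t\u a, \emph{Shokurov's ACC conjecture for log canonical thresholds on smooth varieties}, Duke Math. J. \textbf{152} (2010).
\bibitem[dFEM11]{dFEM11} T.~de Fernex, L.~Ein, M.~Musta\c t\u a, \emph{Log canonical thresholds on varieties with bounded singularities}, in Classification of algebraic varieties, EMS, 2011.
\bibitem[dFM09]{dFM} T.~de Fernex, M.~Musta\c t\u a, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009).
\bibitem[Har98]{Hara} N.~Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. \textbf{120} (1998).
\bibitem[HW02]{HW} N.~Hara, K.-i.~Watanabe, \emph{F-regular and F-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002).
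\bibitem[Hei21]{Heitmann} R.~Heitmann, \emph{The \'etale locus in complete local rings}, Contemp. Math. \textbf{773} (2021).
\bibitem[Hub98]{Huber} R.~Huber, \emph{A finiteness result for direct image sheaves on the \'etale site of rigid analytic varieties}, J. Algebraic Geom. \textbf{7} (1998).
\bibitem[IR15]{IR} S.~Ishii, A.~J.~Reguera, \emph{Singularities in arbitrary characteristic via jet schemes}, arXiv:1510.05210.
\bibitem[Kol08]{Kollar} J.~Koll\'ar, \emph{Which powers of holomorphic functions are integrable?}, arXiv:0805.0756.
\bibitem[KM98]{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[MS21]{MS} L.~Ma, K.~Schwede, \emph{Singularities in mixed characteristic via perfectoid big Cohen--Macaulay algebras}, Duke Math. J. \textbf{170} (2021).
\bibitem[MS97]{MeS} V.~B.~Mehta, V.~Srinivas, \emph{A characterization of rational singularities}, Asian J. Math. \textbf{1} (1997).
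\bibitem[Sch13]{survey} P.~Scholze, \emph{Perfectoid spaces: a survey}, in Current developments in mathematics 2012, Int. Press, 2013.
\bibitem[Sch17]{diamonds} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.
\bibitem[Stacks]{stacks} The Stacks Project Authors, \emph{The Stacks Project}.
\bibitem[TY26]{TY} T.~Takamatsu, S.~Yoshikawa, \emph{Non-quasi-$F$-split canonical affine fourfolds exist in every characteristic}, arXiv:2602.14792.
\bibitem[Tem18]{Temkin} M.~Temkin, \emph{Functorial desingularization over $\mathbf Q$: boundaries and the embedded case}, Israel J. Math. \textbf{224} (2018).
\bibitem[Yob19]{Yobuko} F.~Yobuko, \emph{Quasi-Frobenius splitting and lifting of Calabi--Yau varieties in characteristic $p$}, Math. Z. \textbf{292} (2019).
\bibitem[Yos25a]{Yos1} S.~Yoshikawa, \emph{Computation method for perfectoid purity and perfectoid BCM-regularity}, arXiv preprint, February 2025.
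\bibitem[Yos25b]{Yos2} S.~Yoshikawa, \emph{A criterion for perfectoid purity and the rationality of thresholds}, arXiv preprint, 2025.
\bibitem[Yos26]{Yos3} S.~Yoshikawa, \emph{Perfectoid splitting and global $+$-regularity for smooth hypersurfaces}, arXiv:2604.27270.
\end{thebibliography}

\end{document}
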